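\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\En}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\title[Lipschitz functions and cable-graph percolation]{Uniform Lipschitz functions, the Gaussian free field and cable-graph percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The sign clusters of the Gaussian free field on a cable graph can be described via a uniformly chosen Lipschitz function on a graph with random edge lengths. We study what remains of their theory when all lengths are set equal to one, so that no Gaussian structure is left. We prove that the covariance of a uniform real-valued Lipschitz function on $\Z^d$ is comparable to the Green's function, and that this function converges to the Gaussian free field for every $d\ge2$. In particular it is localized when $d\ge3$, which answers a question going back to Brascamp, Lieb and Lebowitz. Its sign clusters are then exactly critical, with the exponents $\beta=1$ and $\eta=0$ of loop-soup clusters. We also derive an exact multi-point identity that holds for both models.
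\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Informal overview}
Much is known about the sign clusters of the Gaussian free field (GFF) on the cable graph of $\Z^d$, and this knowledge has two sources. One is that the sign of each cluster can be flipped. The other is that the clusters can be rewritten in terms of Brownian paths, most sharply through Werner's switching identity \cite{W}. The second feature is tied to the Gaussian law, and one would like to know whether the large-scale picture is tied to it as well.

There is a simple way to separate the two. Since
\begin{equation}\label{slice}
e^{-ct^2/2}=\int_0^\infty 1_{|t|\le y}\; cy\,e^{-cy^2/2}\,dy,
\end{equation}
one can attach a random length $y_e$ to each edge in such a way that, given these lengths, the GFF $\phi$ is uniform among the functions with $|\phi_z-\phi_{z'}|\le y_e$ on every edge $e=(z,z')$. The edges with $|\phi_z|+|\phi_{z'}|>y_e$ then have the law of those on which the cable-graph field does not vanish.

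Now replace every $y_e$ by $1$. Signs of clusters can still be flipped, but there is no loop-soup and no switching, and in $\Z^3$ it is not even clear that the field stays bounded. We will show that the Green's function and the GFF nevertheless reappear at large scales, and that the clusters are again exactly critical.

\subsection*{Background}
Let us recall what is known on either side.
\begin{itemize}
\item (Cable graphs). Lupu \cite{L} identified the sign clusters with clusters of Brownian loops, computed their two-point function and showed that they are finite. The set $\{\phi>-a\}$ percolates for all $a>0$, with density $P[|\phi_0|<a]$, see \cite{DPR}. Lupu and Werner \cite{LW} studied the pseudo-metric given by the local time of the field at $0$. The order of the one-arm probability is now known in all dimensions (see \cite{G} and the references therein), and the clusters have a conformally invariant scaling limit when $d=3,4,5$ \cite{CD}.

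\item (Lipschitz functions). The uniform Lipschitz function is the gradient model with the ``hammock'' potential. The question of its fluctuations goes back to \cite{BLL}. Peled \cite{P} proved localization in sufficiently high dimensions, and Mi\l o\'s and Peled \cite{MP} proved a logarithmic lower bound for the variance when $d=2$. The upper bounds of \cite{MaP,D,Se} cover many degenerate or non-convex potentials, but not this one. Convergence to the GFF is classical for uniformly convex potentials \cite{NS,GOS}. It was recently obtained for Lipschitz height models on the triangular lattice \cite{O}. To our knowledge, localization in low dimensions $d\ge3$ and convergence to the GFF on $\Z^d$ were open. Cluster reflections for such surfaces appear in \cite{Sh,CP}.
\end{itemize}

\subsection*{The results}
Fix $d\ge2$. Constants $c,C$ are positive and depend only on $d$, unless other data have been fixed. Let $\T=(\Z/L\Z)^d$ with $L\ge10$, and let $\Lambda$ be a non-empty proper subset of $\T$. This covers all finite subsets of $\Z^d$. Edges $e=(z,z')$ are oriented in the positive directions, and $\nabla_e\phi=\phi_{z'}-\phi_z$. We choose $\phi$ uniformly in the polytope
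$$\mathcal P_\Lambda=\{\phi\in\R^{\T}:\ \phi=0\hbox{ off }\Lambda,\ |\nabla_e\phi|\le1\hbox{ for all }e\}\subset\R^\Lambda .$$
Let $G_\Lambda$ be the inverse of the graph Laplacian with zero boundary conditions off $\Lambda$.

\begin{theorem}[Comparison with the Green's function]\label{T1}
For all $L$, $\Lambda$ and $f\in\R^\Lambda$,
$$c\,\langle f,G_\Lambda f\rangle\le\Var\langle f,\phi\rangle\le C\,\langle f,G_\Lambda f\rangle .$$
Moreover, if $\Psi$ is a $C^1$ function of $(\nabla_e\phi)_e$ with partial derivatives $\Psi_e$, then
\begin{equation}\label{BL}
\Var\Psi\le C\sum_e\|\Psi_e\|_\infty^2 .
\end{equation}
\end{theorem}

So the variance at the center of a box of side $n$ is of order $\log n$ when $d=2$, and it is bounded when $d\ge3$.

When $\T\setminus\Lambda$ is a single point, the law of $\nabla\phi$ does not depend on that point, and we call it the periodic measure. From now on, $\mu$ denotes any subsequential limit of the periodic measures as $L\to\infty$. (See \cite{Sh} for uniqueness, which we will not need.) For $g\in C_c^\infty(\R^d,\R^d)$, let
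$$F_N=N^{-d/2}\sum_{z\in\Z^d}\sum_{i=1}^d g_i(z/N)\,(\phi_{z+\mathbf e_i}-\phi_z),$$
and let $\Pi g$ be the orthogonal projection of $g$ on the $L^2$-closure of $\{\nabla U: U\in C_c^\infty\}$.

\begin{theorem}[Convergence to the GFF]\label{T2}
There is $\kappa\in(0,\infty)$ such that under $\mu$, for every $g$, $F_N$ converges in law to a centered Gaussian variable with variance $\kappa^{-1}\int|\Pi g|^2$.
\end{theorem}

In other words, the rescaled field converges to the GFF with covariance $(-\kappa\Delta)^{-1}$.

When $d\ge3$, Theorem \ref{T1} shows that $\mu$ is the law of the gradient of a centered stationary field $\phi$. Call an edge \emph{open} if $|\phi_z|+|\phi_{z'}|>1$. The connected components of open edges are the \emph{sign clusters}, and $x\leftrightarrow y$ means that $x$ and $y$ are in the same one. Let $\theta(h)$ be the probability that $0$ is in an infinite cluster of edges with $\phi_z+\phi_{z'}>2h+1$. These clusters play the role of the components of $\{\phi>h\}$ on the cable graph.

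\begin{theorem}[The sign clusters are critical]\label{T3}
Let $d\ge3$.
\begin{enumerate}
\item $\theta(h)=0$ for all $h\ge0$, and $\theta(-a)=P[|\phi_0|<a]$ for all $a>0$. In particular $\theta(-a)\asymp a$ as $a\to0$.
\item The two-point function $\tau(x,y)=E[|\phi_x\phi_y|1_{x\leftrightarrow y}]$ satisfies $\sum_{|x|\le r}\tau(0,x)\asymp r^2$. Its triangle diagram is finite if and only if $d>6$.
\item $E[|\phi_0|\,1_{\{\text{the cluster of $0$ has diameter at least }r\}}]\ge c\,r^{-(d-2)/2}$ for all $r\ge1$.
\end{enumerate}
\end{theorem}

Part (1) says that the edges whose midpoint has height above $t$ percolate exactly when $t<1/2$. The exponent in (3) is the loop-soup one-arm exponent for $d=3,4,5$. It rules out the mean-field value $2$ in these dimensions.

Our last statement is an exact identity shared by the two models. Consider a finite connected graph with edge lengths $y_e>0$ and a non-empty set $B$ of boundary vertices. For $s\in\R^B$, let $\mathcal P^s$ be the set of functions equal to $s$ on $B$ with $|\nabla_e\phi|\le y_e$ for all $e$. For $\psi\in\mathcal P^0$, let $\delta$ be the path pseudo-metric in which $e=(z,z')$ has length $(y_e-|\psi_z|-|\psi_{z'}|)_+$.

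\begin{theorem}[The Lipschitz identity]\label{T4}
If $\psi$ is uniform in $\mathcal P^0$, then for every $s\in\R^B$,
$$P\big[\,|s_b-s_{b'}|\le\delta(b,b')\hbox{ for all }b,b'\in B\,\big]=\Vol(\mathcal P^s)/\Vol(\mathcal P^0).$$
For the local-time pseudo-metric $\delta$ of a cable-graph GFF with zero boundary conditions on $B$, the same probability equals $\exp(-\mathcal D(s)/2)$, where $\mathcal D(s)$ is the Dirichlet energy of the harmonic extension of $s$.
\end{theorem}

Some comments are in order.
\begin{enumerate}
\item For two boundary points, the Gaussian formula is due to Lupu and Werner \cite{LW}. They also showed that the joint law of three distances is not determined by the effective conductances. Theorem \ref{T4} gives a family of multi-point events whose probabilities are.

\item The idea behind Theorem \ref{T1} is to solve a Neumann problem in the polytope. This is the approach of Helffer and Sj\"ostrand \cite{HS}, in the form used for convex bodies by Klartag \cite{K}. There is no curvature to exploit. However, the boundary condition forces one function per edge to vanish on the facet where that edge is tight, and we show that this facet is within bounded reach of a typical configuration. Theorem \ref{T2} then follows the homogenization philosophy of \cite{NS}, using two-scale limits \cite{BMW} and Stein's characterization of the Gaussian law.

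\item We do not prove upper bounds for the one-arm probability, nor the convergence of the sign clusters to the limit of \cite{CD}. Our results also say nothing about the level sets of the discrete GFF at their critical height.
\end{enumerate}

Sections \ref{S2}, \ref{S3}, \ref{S4} and \ref{S5} contain the proofs of Theorems \ref{T1}, \ref{T2}, \ref{T3} and \ref{T4} respectively. The last one can be read independently.

\section{Comparison with the Green's function}\label{S2}

We write $\partial_y$ for the derivative with respect to $\phi_y$, and $|\partial g|^2=\sum_y(\partial_yg)^2$. The norms $\|\cdot\|_p$ refer to the uniform probability measure on $\mathcal P=\mathcal P_\Lambda$. The \emph{slack} of an edge is $\sigma_e=1-|\nabla_e\phi|$.

\subsection{Few edges are almost tight}
Estimates of the following type are in \cite{MP,CP}. Here is a short proof.

\begin{lemma}\label{rare}
For $\eps\le1/(8d)$ and any $k$ distinct edges, the probability that all of them have slack at most $\eps$ is at most $(8d\eps)^{k/(4d)}$.
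\end{lemma}

\begin{proof}
We can assume that each edge has an endpoint in $\Lambda$. Extract vertex-disjoint edges $e_1,\dots,e_n$ with $n\ge k/(4d)$, and let $v_j\in\Lambda$ be an endpoint of $e_j$. Let $S_j$ be the section of $\mathcal P$ on which $\nabla_{e_1}\phi=\dots=\nabla_{e_j}\phi=0$. We measure its volume in the coordinates other than $v_1,\dots,v_j$.

The set $S_j$ is convex and symmetric, so under its uniform measure each $\nabla_e\phi$ has a symmetric unimodal law on $[-1,1]$. Hence, with probability at least $1/2$, all $2d$ edges at $v_j$ have slack at least $1/(4d)$. On this event, one can move $\phi_{v_j}$ by any amount in $[-1/(4d),1/(4d)]$ and stay in $S_{j-1}$. Thus $\Vol(S_j)\le4d\Vol(S_{j-1})$.

It follows that the density of $(\nabla_{e_j}\phi)_{j\le n}$ is at most $(4d)^n$ at the origin. This density is even and log-concave, so it is maximal there. It remains to integrate it over a set of volume $(2\eps)^n$.
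\end{proof}

For a vertex $v$, let $W_v=\{z\in\T:\ |\phi_z-\phi_v|>\dist(z,v)-4\}$, where $\dist$ is the graph distance.

\begin{lemma}\label{cone}
One has $E[100^{|W_v|}]\le C$.
\end{lemma}

\begin{proof}
Use coordinates in $(-L/2,L/2]^d$ centered at $v$. The function $\dist(z,v)-|\phi_z-\phi_v|$ is non-negative, and it increases by at least $\sigma_e$ along any edge $e$ that moves away from $v$. So $W_v$ is stable under moving a coordinate one step towards $0$, and in particular it is connected.

Call a ray any maximal segment of $W_v$ along which one coordinate moves away from $0$, starting from $0$, while the others stay fixed. Rays are edge-disjoint, and the slacks along a ray sum to less than $4$. So on a ray of length at least $K$, at least half of the edges have slack at most $8/K$.

Every point of $W_v$ outside $(-K,K)^d$ is the outer endpoint of an edge on such a long ray. If $|W_v|=n\ge2(2K)^d$, then $W_v$ therefore contains at least $n/4$ edges of slack at most $8/K$. There are at most $C^n$ choices for a connected set of size $n$ containing $v$ together with a subset of its edges. By Lemma \ref{rare},
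$$P[|W_v|=n]\le C^n(64d/K)^{n/(16d)},$$
and we conclude by choosing $K$ large.
\end{proof}

\subsection{Functions that vanish on a facet}
The next estimate is the key to the whole paper. The point is that its constant does not depend on the dimension of the polytope.

\begin{lemma}\label{facet}
Let $e$ be an edge with an endpoint in $\Lambda$. If $g\in H^1(\mathcal P)$ has zero trace on $\{\sigma_e=0\}$, then $\|g\|_{3/2}\le C\|\partial g\|_2$.
\end{lemma}

\begin{proof}
Let $v\in\Lambda$ and $v'$ be the endpoints of $e$. Let $\mathcal F\subset\mathcal P$ be the set where $|\nabla\phi|\le1/4$ on all edges of the ball of radius $2$ around $v$. We first move from $\mathcal F$ to the facet, and then from $\mathcal P$ to $\mathcal F$.

\emph{From $\mathcal F$ to the facet.} If $v'\in\Lambda$, let $\omega=(1_v-1_{v'})/2$. Otherwise, let $\omega$ be $1$ at $v$, $1/2$ at the neighbours of $v$ in $\Lambda$, and $0$ elsewhere. For $\phi\in\mathcal F$, the edge $e$ becomes tight along $t\mapsto\phi+t\omega$ at a time $t(\phi)\in[0,5/4]$.

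Up to that time the path stays in $\mathcal P$. Indeed, only edges of the ball are affected. Each of them either has the same slack as $e$ (an edge from $v$ to $\Lambda^c$ in the second case), or has gradient at most $1/4+5/8$ in absolute value. Hence $g(\phi)^2\le C\int_0^{t(\phi)}|\partial g|^2(\phi+t\omega)\,dt$ for almost every $\phi\in\mathcal F$, and so
\begin{equation}\label{flat}
\|g1_{\mathcal F}\|_2\le C\|\partial g\|_2 .
\end{equation}

\emph{From $\mathcal P$ to $\mathcal F$.} Let $r(z)=(\dist(z,v)-2)_+$ and $R=\min_{\Lambda^c}r$. Let $m$ be the point of $[-R,R]$ closest to $\phi_v$. Then $|m-\phi_v|\le2$, since $|\phi_v|\le\dist(v,\Lambda^c)$. Let $\phi^*_z$ be the median of the three numbers $m-r(z)$, $\phi_z$ and $m+r(z)$.

The function $\phi^*$ is $1$-Lipschitz, vanishes off $\Lambda$, and is constant on the ball of radius $2$. It differs from $\phi$ only on $W_v$, and by at most $4$. So $T_t\phi=(1-t)\phi+t\phi^*$ belongs to $\mathcal P$, and $T_{3/4}\phi\in\mathcal F$.

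For $t\le3/4$, the map $T_t$ is continuous, piecewise affine and triangular. Its coordinate $v$ is an increasing function of $\phi_v$, and given $\phi_v$, every other coordinate $z$ is an increasing function of $\phi_z$. The slopes are $1$ or $1-t$, and they are $1$ outside $W_v$. So $T_t$ is injective, with Jacobian $J_t\ge4^{-|W_v|}$. For $f\ge0$, H\"older's inequality and Lemma \ref{cone} give
$$\big\||W_v|^{1/2}f\circ T_t\big\|_{3/2}\le\big\|J_t^{1/2}f\circ T_t\big\|_2\;\big\||W_v|^{1/2}J_t^{-1/2}\big\|_6\le C\|f1_{T_t\mathcal P}\|_2 .$$
For smooth $g$ we have $|g|\le|g\circ T_{3/4}|+4|W_v|^{1/2}\int_0^{3/4}|\partial g|\circ T_t\,dt$. Therefore
$$\|g\|_{3/2}\le C\|g1_{\mathcal F}\|_2+C\|\partial g\|_2 .$$
This extends to all of $H^1(\mathcal P)$ by density, and \eqref{flat} concludes.
\end{proof}

\subsection{Tangent vector fields}
Consider for a moment any bounded convex polytope with non-empty interior, with its uniform probability measure. A vector field $u=(u_z)$ with components in $H^1$ is \emph{tangent} if its normal component has zero trace on each facet. Its energy is $\En(u)=\sum_zE|\partial u_z|^2$. In $\mathcal P_\Lambda$ we set $u_z=0$ off $\Lambda$, and tangency then means that $\nabla_eu$ vanishes on $\{\sigma_e=0\}$ for every $e$.

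\begin{lemma}\label{tangent}
(a) For every $\Psi\in L^2$ there is a tangent field $u$ such that $\En(u)=\Var\Psi$ and $\Cov(\Psi,g)=E[\sum_zu_z\partial_zg]$ for all $g\in H^1$.

(b) For every tangent field $u$ and every vector $f$, one has $2\langle f,Eu\rangle-\En(u)\le\Var\langle f,\phi\rangle$.
\end{lemma}

\begin{proof}
We first check that every tangent field satisfies
\begin{equation}\label{bochner}
E[(\dv u)^2]=\sum_{y,z}E[\partial_yu_z\,\partial_zu_y].
\end{equation}
Suppose that $u$ is smooth and vanishes near the faces of codimension two. The difference between the two integrands is the divergence of $u\dv u-(u\cdot\partial)u$. This field is tangent because facets are flat, so \eqref{bochner} holds.

Such fields are $H^1$-dense among tangent fields. Indeed, one can first make $u$ bounded by dividing it by $\max(1,|u|/M)$. One can then cut it off near the faces of codimension two, which have zero capacity. Finally, after a partition of unity, one reflects across the only relevant facet and mollifies. So \eqref{bochner} holds in general.

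For (b), integration by parts gives $E\dv u=0$ and $\langle f,Eu\rangle=-\Cov(\langle f,\phi\rangle,\dv u)$. The claim follows because $E[(\dv u)^2]\le\En(u)$ by \eqref{bochner}.

For (a), let $w$ be the weak solution of $-\sum_z\partial_z^2w=\Psi-E\Psi$ with Neumann boundary conditions. On a bounded convex domain, such a solution with $L^2$ data belongs to $H^2$ \cite[Theorem 3.2.1.3]{Gr}. So $u=\partial w$ is tangent, and the covariance formula is the weak form of the equation. Since $\partial_yu_z$ is symmetric in $y$ and $z$, \eqref{bochner} reads $\Var\Psi=\En(u)$.
\end{proof}

\subsection{The upper bounds}
Let $u$ be the field associated with $\Psi$ by Lemma \ref{tangent}(a). Applying Lemma \ref{facet} to each $\nabla_eu$ and summing gives
\begin{equation}\label{coercive}
\sum_e\|\nabla_eu\|_{3/2}^2\le C\sum_{(z,z')}\|\partial u_{z'}-\partial u_z\|_2^2\le C\En(u)=C\Var\Psi .
\end{equation}
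Since $\Var\Psi=\sum_eE[\Psi_e\nabla_eu]$, the Cauchy--Schwarz inequality yields \eqref{BL}.

For $h=G_\Lambda f$ we have $\langle f,\phi\rangle=\sum_e\nabla_eh\,\nabla_e\phi$ and $\sum_e(\nabla_eh)^2=\langle f,G_\Lambda f\rangle$. So \eqref{BL} contains the upper bound on $\Var\langle f,\phi\rangle$.

\subsection{The lower bound}\label{Slow}
We turn a deterministic function $h$ that vanishes off $\Lambda$ into a tangent field. Let $K_t(z)$ be the cluster of $z$ for the edges of slack at most $t$. Let $A_th(z)$ be the average of $h$ over $K_t(z)$ if $K_t(z)\subset\Lambda$, and $0$ otherwise. For a small $\eps>0$, set
$$\hat h_z=\frac1\eps\int_0^\eps A_th(z)\,dt .$$
This is a continuous piecewise affine function of the slacks, and it vanishes when $z\notin\Lambda$. The field $\hat h$ is tangent, because the endpoints of a tight edge are always in the same cluster.

Let $S_z$ be the sum of $|\nabla_eh|$ over the edges of slack at most $\eps$ in $K_\eps(z)$. Then $|A_th(z)-h_z|\le S_z$ for all $t\le\eps$. The derivative of $\hat h_z$ in $\sigma_e$ vanishes unless $e$ is one of these edges. In that case it is, up to sign, $1/\eps$ times the jump of $t\mapsto A_th(z)$ at $\sigma_e$. Hence
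\begin{equation}\label{hat}
|\hat h_z-h_z|\le S_z,\qquad|\partial\hat h_z|^2\le C\eps^{-2}|K_\eps(z)|\,S_z^2 .
\end{equation}

By Lemma \ref{rare}, $P[|K_\eps(z)|\ge n]\le(C\eps^{1/(4d)})^{n-1}$. Write $D=\sum_e(\nabla_eh)^2$. By Cauchy--Schwarz,
$$\sum_zE\big[|K_\eps(z)|S_z^2\big]\le d\,D\max_zE\big[|K_\eps(z)|^31_{|K_\eps(z)|\ge2}\big],$$
and the last maximum tends to $0$ with $\eps$, uniformly in $L$ and $\Lambda$.

Take $h=G_\Lambda f$. For a small enough $\eps$ depending only on $d$, which we now fix, we get $\langle f,E\hat h\rangle=\sum_e\nabla_eh\,\nabla_eE\hat h\ge D/2$ and $\En(\hat h)\le CD$. Lemma \ref{tangent}(b), applied to a small multiple of $\hat h$, gives $\Var\langle f,\phi\rangle\ge cD$. This completes the proof of Theorem \ref{T1}.

\section{Convergence to the Gaussian free field}\label{S3}

\subsection{Correctors}
The measure $\mu$ is invariant under translations, lattice symmetries and $\phi\mapsto-\phi$. It inherits Lemma \ref{rare}, and it inherits \eqref{BL} for local functions. In particular, spatial averages of local $C^1$ functions concentrate, so $\mu$ is ergodic.

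It also has the Gibbs property. For a box $Q$, given the gradients on the edges that do not touch $Q$, the field in $Q$ is uniform in the polytope $\mathcal P_Q^\phi$ of Lipschitz extensions. To see this, note that invariance under translations of $\phi|_Q$, tested on continuous functions supported where the relevant slacks are positive, passes to the limit. Moreover, no slack vanishes, by Lemma \ref{rare}. Weak derivatives and traces under $\mu$ are understood in $\mathcal P_Q^\phi$, for every box $Q$ and almost every outside configuration.

Let $\mathcal H=L^2(\mu;\ell^2(\Z^d))$. Translations act unitarily on $\mathcal H$, shifting both the configuration and the index. There is no non-zero invariant vector $V$, because $E[V(y)^2]$ would be summable and independent of $y$.

A \emph{corrector of slope $p\in\R^d$} is a translation-covariant family of functions $b_e\in L^1(\mu)$ and $V_z\in\mathcal H$, indexed by edges and vertices, such that:
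\begin{itemize}
\item $b$ sums to zero around every cycle, and $Eb_{(0,\mathbf e_i)}=p_i$.
\item For $e=(z,z')$, the function $b_e$ has weak derivatives $\partial_yb_e=V_{z'}(y)-V_z(y)$, and it has zero trace on $\{\sigma_e=0\}$.
\end{itemize}
Its energy is $\|V_0\|_{\mathcal H}^2$. Correctors exist for every slope. One can take $b=\nabla\hat h$ and $V_z=\partial\hat h_z$, with $h_z=p\cdot z$ and $\Lambda=\Z^d$ in Section \ref{Slow}.

Correctors form a vector space, on which the slope is linear and the energy is quadratic. So the infimum of the energy at slope $p$ is a quadratic form in $p$. By lattice symmetry it equals $\kappa|p|^2$ for some $\kappa\in[0,\infty)$.

\subsection{A lower bound for the variance}

\begin{lemma}\label{recovery}
One has $\kappa>0$ and $\liminf_N\Var_\mu F_N\ge\kappa^{-1}\int|\Pi g|^2$.
\end{lemma}

\begin{proof}
Fix $\gamma>0$, and choose correctors $(b^i,V^i)$ of slope $\mathbf e_i$ and energy at most $\kappa+\gamma$. The quadratic form $\|\sum_ip_iV_0^i\|_{\mathcal H}^2-\kappa|p|^2$ is non-negative and has trace at most $d\gamma$. So it is at most $d\gamma|p|^2$.

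Let $U\in C_c^\infty(\R^d)$. Let $\chi\in C_c^\infty$ take values in $[0,1]$ and be equal to $1$ near the support of $U$. Let $Q=[-RN,RN]^d\cap\Z^d$, with $R$ so large that $(-R,R)^d$ contains the supports of $\chi$ and $g$.

Let $(X_z)_{z\in Q}$ be the $\R^d$-valued primitive of $(b^1,\dots,b^d)$ with zero average over $Q$. We need two facts about it. First, $\partial X^i_z=V^i_z-\bar V^i$, where $\bar V^i$ is the average of $V^i_z$ over $Q$, and $\|\bar V^i\|_{\mathcal H}\to0$ by the mean ergodic theorem. Second,
\begin{equation}\label{sublinear}
\frac1{|Q|}\sum_{z\in Q}E|X_z-z|=o(N).
\end{equation}
Indeed, $b^i$ differs from the average of its translates over a fixed large box by the gradient of a stationary integrable function. That average is $L^1$-close to its mean by the ergodic theorem.

Let $\hat\chi$ be the field built in Section \ref{Slow} from $z\mapsto\chi(z/N)$, with $\Lambda=Q$. Set
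$$u_z=N^{1-d/2}\,\hat\chi_z\,U(X_z/N)\quad\hbox{for }z\in Q,$$
and $u_z=0$ elsewhere. This field is tangent in $\mathcal P_Q^\phi$. Indeed, both $\hat\chi$ and $X$ agree at the endpoints of a tight edge inside $Q$, and $\hat\chi$ vanishes at the endpoints of a tight edge leaving $Q$.

By \eqref{hat}, $|\partial\hat\chi_z|^2\le CN^{-2}|K_\eps(z)|^3$. Also, $U(X_z/N)\,\partial\hat\chi_z$ vanishes unless $|X_z-z|\ge cN$ or $|K_\eps(z)|\ge cN$. By \eqref{sublinear} and Cauchy--Schwarz, the part of $\partial u$ in which $\hat\chi$ is differentiated therefore has energy $o(1)$. The other part is
$$N^{-d/2}\,\hat\chi_z\sum_i\frac{\partial U}{\partial x_i}(X_z/N)\,(V^i_z-\bar V^i).$$
Here we can drop $\bar V^i$. We can also replace $X_z$ by $z$, by \eqref{sublinear} and because the variables $|V_z^i|^2$ are identically distributed and integrable. Hence
$$\limsup_N\sum_zE|\partial u_z|^2\le(\kappa+d\gamma)\int|\nabla U|^2 .$$

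Summation by parts gives $F_N=\langle f,\phi\rangle$, with $f_z=N^{-1-d/2}(-\dv g(z/N)+O(1/N))$ and $f$ supported in $Q$. So $\langle f,Eu\rangle\to\int g\cdot\nabla U$, by \eqref{hat} and \eqref{sublinear}. We apply Lemma \ref{tangent}(b) in $\mathcal P_Q^\phi$, average over the outside, and let $N\to\infty$ and then $\gamma\to0$. This gives
$$\liminf_N\Var_\mu F_N\ge2\int g\cdot\nabla U-\kappa\int|\nabla U|^2 .$$
The left side is finite by \eqref{BL}, for every $g$. This forces $\kappa>0$, and we conclude by optimizing over $U$.
\end{proof}

\subsection{The matching upper bound, and Gaussianity}
For each $N$, choose $L=L(N)\ge N^2$ in the subsequence that defines $\mu$. We take it so large that the law and the variance of $F_N$ under the periodic measure are within $1/N$ of those under $\mu$. In this subsection, $E$ refers to that torus, pinned at a point at maximal distance from the origin.

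Let $u$ be the field associated with $F_N$ by Lemma \ref{tangent}(a). Let $\Gamma_N=\langle f,u\rangle$, which is the expression defining $F_N$ with $u$ in place of $\phi$. For every $C^1$ function $Z$,
\begin{equation}\label{stein}
E[F_NZ(F_N)]=E[\Gamma_NZ'(F_N)],\qquad\hbox{and in particular}\quad E\Gamma_N=\Var F_N=\En(u).
\end{equation}
Put $s^2=\kappa^{-1}\int|\Pi g|^2$. Passing to a subsequence, we can assume that $F_N$ converges in law to some $F$ and that $\Var F_N\to v$. By Lemma \ref{recovery}, $v\ge s^2$.

\begin{lemma}\label{two}
One has $v=s^2$. Moreover, $E[\Gamma_N\zeta(F_N)]\to s^2E[\zeta(F)]$ for every $C^1$ function $\zeta:\R\to[1/4,3/4]$ with bounded derivative.
\end{lemma}

\begin{proof}
Write $\zeta_N=\zeta(F_N)$ and $\alpha=E\zeta(F)$. The plan is to extract from $\zeta_Nu$ a corrector at almost every macroscopic point.

\emph{The limit.} For $x\in\R^d$ and $a=\lfloor Nx\rfloor$, let $\phi^a$ be the gradient configuration seen from $a$, and set
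$$b^N_e(x)=N^{d/2}\zeta_N\nabla_{e+a}u,\qquad V^N_z(y;x)=N^{d/2}\zeta_N\,\partial_{y+a}u_{z+a}.$$
A test function $\Theta(x,\phi)$ is a finite sum of products of a $C^1_c$ function of $x$ and a $C^1$ function of finitely many gradients. By \eqref{coercive}, $b_e^N$ is bounded in $L^{3/2}$, locally in $x$. Likewise $V^N_z$ is bounded in $L^2$. The law of $\phi^a$ tends to $\mu$. So, along a further subsequence, there are $b_e\in L^{3/2}_{\rm loc}(dx\otimes\mu)$ such that
$$\int E[b^N_e(x)\Theta(x,\phi^a)]\,dx\to\int E_\mu[b_e(x)\Theta(x,\phi)]\,dx$$
for all test functions. The same holds for $V^N_z(y;x)$, with limits $V_z(y;x)$.

For finitely many test functions $\Theta_y$, Cauchy--Schwarz gives
$$\Big(\sum_y\int E[V_0^N(y;x)\Theta_y]\,dx\Big)^2\le\sum_zE[\zeta_N|\partial u_z|^2]\ \times\ E\Big[\zeta_N\sum_y\int\Theta_y(x,\phi^a)^2dx\Big].$$
By \eqref{BL}, the last sum of integrals has variance $O(N^{-d})$. So the second factor tends to $\alpha\sum_y\int E_\mu[\Theta_y^2]\,dx$. By duality,
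\begin{equation}\label{lsc}
\int\|V_0(x)\|_{\mathcal H}^2\,dx\le\alpha\liminf_N\sum_zE[\zeta_N|\partial u_z|^2].
\end{equation}

\emph{The limit is a corrector for almost every $x$.} Translation covariance holds because changing $a$ by a fixed vector moves $x$ by $O(1/N)$. The cycle condition passes to the limit.

Now fix $y$ and $e=(z,z')$. Let $\psi$ be a local $C^1$ function that vanishes in a neighbourhood of $\{\sigma_{e'}=0\}$ for each edge $e'\ne e$ at $y$. The function $\zeta_N\psi(\phi^a)\nabla_{e+a}u$ has zero trace on every facet whose normal involves the coordinate $y+a$. So its derivative in that coordinate has zero mean. Since $\partial_{y+a}\zeta_N=O(N^{-1-d/2})$, we get in the limit
$$E_\mu[b_e(x)\,\partial_y\psi]=-E_\mu\big[(V_{z'}(y;x)-V_z(y;x))\,\psi\big].$$
By separability, this holds for almost every $x$, simultaneously for all $e$, $y$ and $\psi$.

After conditioning on the outside of a box, these identities identify the weak derivatives of $b_e(x)$. Since $\psi$ need not vanish on $\{\sigma_e=0\}$, they also show that $b_e(x)$ has zero trace there. (Almost surely, distinct edges give distinct facets of $\mathcal P_Q^\phi$.) So $(b(x),V(x))$ is a corrector.

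\emph{Comparison of energies.} Let $p(x)$ be the slope of this corrector. The function $p$ is the weak limit of the rescaled discrete gradients of $z\mapsto E[\zeta_Nu_z]$, which are bounded in $L^2$ by \eqref{coercive}. So $p$ is in $L^2$ and is curl-free, that is, $p=\Pi p$. Furthermore, $E[\Gamma_N\zeta_N]\to\int g\cdot p$.

Repeat all this with $1-\zeta$ in place of $\zeta$, which gives $\alpha'=1-\alpha$ and a slope $p'$. By \eqref{stein}, \eqref{lsc} and the definition of $\kappa$,
$$v=\int g\cdot(p+p')\qquad\hbox{and}\qquad v\ge\frac\kappa\alpha\int|p|^2+\frac\kappa{\alpha'}\int|p'|^2 .$$
Writing $v=2v-v$ and completing the squares, we find
$$v\le s^2-\frac\kappa\alpha\int\Big|p-\frac\alpha\kappa\Pi g\Big|^2-\frac\kappa{\alpha'}\int\Big|p'-\frac{\alpha'}\kappa\Pi g\Big|^2 .$$
Since $v\ge s^2$, we get $v=s^2$ and $p=\alpha\Pi g/\kappa$, so that $\int g\cdot p=\alpha s^2$. This limit does not depend on the subsequence, which proves the lemma.
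\end{proof}

Let $Z$ be $C^2$, with $Z$, $Z'$ and $Z''$ bounded. Apply Lemma \ref{two} to $\zeta=1/2+tZ'$ for a small $t>0$, and let $N\to\infty$ in \eqref{stein}. This gives $E[FZ(F)]=s^2E[Z'(F)]$. Taking for $Z$ sines and cosines shows that $F$ is centered Gaussian with variance $s^2$. This proves Theorem \ref{T2}.

\section{Consequences for the sign clusters}\label{S4}

Let $d\ge3$ and let $G$ be the Green's function of $\Z^d$. For finitely supported $f$ with zero sum, Theorem \ref{T1} gives in the limit
\begin{equation}\label{cov}
c\,\langle f,Gf\rangle\le\Var_\mu\langle f,\phi\rangle\le C\,\langle f,Gf\rangle .
\end{equation}
So the difference between $\phi_x$ and the average of $\phi$ over a growing box converges in $L^2$. This defines the stationary ergodic field $\phi$, and \eqref{cov} then holds for all finitely supported $f$. Its marginals are even and log-concave. It has the Gibbs property, since local changes do not affect the limit of the averages.

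The \emph{clusters at level $h$} are the sign clusters of $\phi-h$. Recall that $|s|+|t|=\max(|s+t|,|s-t|)$. So an edge is open at level $h$ exactly when $|\phi_z+\phi_{z'}-2h|>1$, and $\phi-h$ has a constant sign on each cluster.

Reflecting $\phi$ about $h$ on one cluster preserves the Lipschitz constraints and the open edges. By the Gibbs property, reflecting the cluster of a given vertex, when this cluster is finite, preserves the law. Hence
\begin{equation}\label{sign}
E[\operatorname{sgn}(\phi_0-h)]=\theta(h)-\theta(-h).
\end{equation}

\begin{lemma}\label{BK}
For each $h$, there is almost surely at most one infinite positive cluster at level $h$.
\end{lemma}

\begin{proof}
Let $Q$ be a box, and set $\phi'_z=\max(\phi_z,h+2-\dist(z,Q))$. Since $\phi_0$ has exponential tails, $\phi'=\phi$ outside some finite box $Q'$. The function $\phi'$ is $1$-Lipschitz. Its positive open edges include those of $\phi$ and all edges of $Q$.

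Requiring these edges to be positive and open defines a non-empty relatively open subset of $\mathcal P_{Q'}^\phi$, which has positive volume. So a local modification can merge all positive clusters that meet $Q$, without closing any positive edge.

The argument of Burton and Keane \cite{BK} now applies. The number of infinite positive clusters is almost surely constant. Merging excludes every finite value larger than one. If the number were infinite, merging would create a cluster with at least three ends, which is impossible for a translation-invariant percolation on $\Z^d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
(1) Suppose that $\theta(h_0)>0$ for some $h_0>0$. By symmetry and ergodicity, infinite clusters of both signs then exist at every level in $(-h_0,h_0)$.

Consider the field on the torus pinned at one point, seen from a uniformly chosen vertex. By Theorem \ref{T1} it is tight, so it has a translation-invariant subsequential limit with gradient law $\mu$. This limit can be written as $\phi-H$, where $H$ is translation-invariant. By ergodicity, $H$ is independent of $\phi$. Box averages on the torus have symmetric unimodal laws, and so does $H$. Hence $P[|H|<h_0]>0$.

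So there are $x$, $y$ and $q>0$ such that, with probability larger than $q$, the point $x$ is in an infinite positive cluster of $\phi-H$ and $y$ is in an infinite negative one. Fix $R$. On large tori of the subsequence, with probability at least $q$, the two corresponding clusters have these signs and reach distance $R$.

On the torus, flipping the cluster of $y$ preserves the law. So with probability at least $q$, the points $x$ and $y$ are in distinct positive clusters that reach distance $R$. Letting $L\to\infty$ and then $R\to\infty$, we find two infinite positive clusters at level $H$ with positive probability. This contradicts Lemma \ref{BK}.

Thus $\theta(h)=0$ for $h>0$, and \eqref{sign} gives $\theta(-a)=P[|\phi_0|<a]$. This is of order $a$, because $\phi_0$ is even and log-concave with variance in $[c,C]$. Letting $a\to0$ shows that $\theta(0)=0$.

(2) All sign clusters are finite, so their signs are independent and fair given $|\phi|$. Therefore $\tau(x,y)=E[\phi_x\phi_y]$. Since $\tau\ge0$, applying \eqref{cov} to indicators of boxes gives $\sum_{|x|\le r}\tau(0,x)\asymp r^2$. Also by \eqref{cov}, $\tau$ has a spectral density comparable to $|k|^{-2}$. The triangle diagram is the integral of the cube of this density, which is finite exactly when $d>6$.

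(3) Let $Q$ be a box of side $Kr$. For each sign cluster, let $M$ be the sum of $|\phi|$ over its intersection with $Q$. By \eqref{cov}, $E\sum M^2\ge c(Kr)^{d+2}$. By (2), clusters of diameter less than $r$ contribute at most $C(Kr)^dr^2$ to this sum. We fix $K$ so large that the sum $\sum'$ over the other clusters satisfies $E\sum'M^2\ge cr^{d+2}$.

Independence of the signs and log-concavity give $E\sum M^4\le E[(\sum_{z\in Q}\phi_z)^4]\le Cr^{2(d+2)}$. By H\"older's inequality, $E\sum'M^2\le(E\sum'M)^{2/3}(E\sum M^4)^{1/3}$. Hence $E\sum'M\ge cr^{(d+2)/2}$, and it remains to divide by $|Q|$.
\end{proof}

\section{An identity shared by the two models}\label{S5}

We finally prove Theorem \ref{T4}. The map below is a finite-dimensional version of the L\'evy transformation of \cite{LW}, adapted to arbitrary boundary values.

Put $w=|\psi|$ and $\lambda_e=(y_e-w_z-w_{z'})_+$. The possible $w$ are the non-negative elements of $\mathcal P^0$. Outside a null set, $\lambda_e>0$ on all edges touching $B$. Let $k(w)$ be the number of components formed by the vertices outside $B$ and the edges with $\lambda_e=0$. One sign can be chosen freely on each component, so $w$ has density $2^{k(w)}/\Vol(\mathcal P^0)$.

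Let $\mathcal W^s$ be the set of $w$ for which $s$ is $1$-Lipschitz for $\delta$. For $w\in\mathcal W^s$, define
$$\ell_z=\min_{b\in B}\big(s_b+\delta(z,b)\big),\qquad\phi=\ell-w .$$
It suffices to show that $w\mapsto\phi$ is a bijection from $\mathcal W^s$ onto $\mathcal P^s$, with Jacobian $2^{k(w)}$. We use the notation $U_e=(y_e+\phi_z+\phi_{z'})/2$, so that
\begin{equation}\label{U}
y_e-w_z-w_{z'}=2U_e-\ell_z-\ell_{z'} .
\end{equation}

\emph{The map is well defined and injective.} We have $\ell=s$ on $B$, and $|\nabla_e\phi|\le\lambda_e+|\nabla_ew|\le y_e$. So $\phi\in\mathcal P^s$.

If \eqref{U} is negative, then $\ell_z=\ell_{z'}>U_e$. Otherwise $U_e\ge\max(\ell_z,\ell_{z'})$, with equality when $|\nabla_e\ell|=\lambda_e$. In both cases,
\begin{equation}\label{minimax}
\ell_z\le\max(U_e,\ell_{z'})\quad\hbox{and}\quad\ell_{z'}\le\max(U_e,\ell_z).
\end{equation}
Also, $U_e\ge s_b$ when $e$ touches $b\in B$. So for $z\notin B$, the maximum of $U$ along any path from $z$ to $B$ is at least $\ell_z$. There is equality along a path that realizes the minimum defining $\ell_z$. Thus $\ell_z$ is the minimum over paths of the maximum of $U$. It is therefore determined by $\phi$, and so is $w$.

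\emph{The map is onto.} Given $\phi\in\mathcal P^s$, define $\ell$ by this minimax formula off $B$ and by $\ell=s$ on $B$. Put $w=\ell-\phi$, which is non-negative and vanishes on $B$.

Then \eqref{minimax} holds, so each edge is of one of two types. If $\ell_z=\ell_{z'}>U_e$, then $\lambda_e=0$ and $|\nabla_ew|=|\nabla_e\phi|\le y_e$. If $U_e\ge\max(\ell_z,\ell_{z'})$, then \eqref{U} gives $\lambda_e\ge|\nabla_e\ell|$ and $w_z+w_{z'}\le y_e$. So $w\in\mathcal P^0$ and $\ell$ is $1$-Lipschitz for $\delta$. In particular $w\in\mathcal W^s$.

Now take a minimal spanning tree for the weights $U$, with $B$ contracted to a point. On each step from a vertex $z$ to a vertex $z'$ of a tree path to $B$, one has $\ell_z=\max(U_e,\ell_{z'})$. By \eqref{U}, this means that $\ell_z-\ell_{z'}=\lambda_e$. Hence $\ell=\min_b(s_b+\delta(\cdot,b))$, as required.

\emph{The Jacobian.} The map is piecewise affine. On each piece, every component $K$ has an edge $e$ from some $v\in K$ to a vertex $v'$, which lies in $B$ or in a component with smaller $\ell$, such that
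$$\phi_z=\ell_{v'}+y_e-w_{v'}-w_v-w_z\quad\hbox{for all }z\in K .$$
When components are ordered by the value of $\ell$, the derivative is block triangular. The block of $K$ is the linear map $(w_z)\mapsto(-w_z-w_v)$, which has determinant $\pm2$. This proves the first statement of Theorem \ref{T4}.

\emph{The Gaussian case.} Multiply the identity by $\Vol(\mathcal P^0)$ and integrate it against $\prod_ec_ey_e\,e^{-c_ey_e^2/2}dy_e$, where the $c_e$ are the conductances. By \eqref{slice}, $\Vol(\mathcal P^s)$ turns into the Gaussian partition function with boundary values $s$. This equals $e^{-\mathcal D(s)/2}$ times the one with zero boundary values.

On the other side, $\psi$ becomes a GFF with zero boundary conditions. Given $\psi$, the $\lambda_e$ are independent, with
$$P[\lambda_e>l\mid\psi]=\exp\Big(-\frac{c_e}2\big[(|\psi_z|+|\psi_{z'}|+l)^2-(\psi_z-\psi_{z'})^2\big]\Big),\qquad l\ge0 .$$
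This is the law of the local time at $0$ of a Brownian bridge of duration $1/c_e$ from $\psi_z$ to $\psi_{z'}$, see \cite[(1.1)]{LW}. So $\delta$ is the local-time pseudo-metric, and the proof is complete.

\end{document}
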